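\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\Tma{T_{\mathrm{max}}}
\newcommand\eps{\varepsilon}
\newcommand\Lc{{\mathcal L}}
\newcommand\Dc{{\mathcal D}}
\newcommand\Kc{{\mathcal K}}
\newcommand\Oc{{\mathcal O}}
\newcommand\Step[1]{\medskip\noindent{\sc Step~#1.}\quad}

\title[Global regularity for the nonlinear Schr\"odinger equation]{The sharp dimension for global regularity of the nonlinear Schr\"odinger equation with a smooth nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the equation $iu_t+\Delta u=g(u)$ in $\R^N$, where $g$ is smooth with bounded derivatives. We prove that smooth solutions are global for every such $g$ if and only if $N\le 13$. The positive result extends to defocusing nonlinearities of energy-subcritical growth, for which global classical solutions were known up to $N=11$. For every $N\ge 14$, we construct a bounded, Hamiltonian nonlinearity and a Gaussian initial value whose solution blows up in finite time.
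\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with smooth solutions of the Cauchy problem
\begin{equation}\label{NLS}\tag{NLS}
\begin{cases}
iu_t+\Delta u=g(u),\\
u(0)=\varphi,
\end{cases}
\end{equation}
in $\R^N$, where $g:\C\to\C$ is of class $C^\infty$ in the real sense and $g(0)=0$. The corresponding integral equation is
\begin{equation}\label{NLSI}
u(t)=e^{it\Delta}\varphi-i\int_0^te^{i(t-s)\Delta}g(u(s))\,ds.
\end{equation}
If $m>N/2$ is an integer and $\varphi\in H^m(\R^N)$, then \eqref{NLS} has a unique maximal solution $u\in C([0,\Tma),H^m(\R^N))$, and
\begin{equation}\label{fAlt}
\Tma<\infty\quad\Longrightarrow\quad u\notin L^\infty((0,\Tma)\times\R^N).
\end{equation}
(See \cite[Theorem~4.10.1]{Caz}.) In particular, $\Tma$ does not depend on $m$.

When $g$ is globally Lipschitz, or defocusing and energy-subcritical, there is a global $H^2$ solution in every dimension, see Kato~\cite{Kato}. Whether this solution remains smooth is an old question. The difficulty is that $g(u)$ may oscillate much faster than $u$ where $u$ is large. For gauge invariant nonlinearities with suitable growth, global smooth solutions were obtained in dimensions $N\le7$, see Pecher and von Wahl~\cite{PvW}, Ginibre and Velo~\cite{GV}. Higher dimensions were reached by Tsutsumi and Hayashi~\cite{TH}, and in 1986 by Hayashi~\cite{Hay}, whose result covers $6\le N\le11$. We know of no later improvement of the dimension. For the wave equation, global regularity holds if $N\le9$, see Brenner and von Wahl~\cite{BvW}, while Tao~\cite{Tao} constructed for $N\ge11$ a (non-Hamiltonian) system whose nonlinearity has bounded derivatives and for which it fails.

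Our main result determines the exact dimension for the Schr\"odinger equation.

\begin{thm}\label{eMain}
The following properties hold.
\begin{enumerate}[{\rm(i)}]
\item\label{eMain1} (Global regularity.) Suppose $N\le13$ and that $Dg$, $D^2g$, $D^3g$ are bounded. If $m\ge7$ and $\varphi\in H^m(\R^N)$, then $\Tma=\infty$.
\item\label{eMain2} (Blowup.) Suppose $N\ge14$. There exist $G\in C^\infty(\C,\R)$, which vanishes near $0$ and is bounded together with all its derivatives, and a complex Gaussian $\varphi\in\mathcal S(\R^N)$, such that the solution of \eqref{NLS} with $g=\partial G/\partial\overline z$ satisfies $\Tma<\infty$.
\end{enumerate}
\end{thm}

The regularity result allows $Dg$ to grow at infinity.

\begin{thm}\label{eGrow}
Suppose $4\le N\le13$, $0\le\alpha\le1$, $(N-4)\alpha\le4$, and
\begin{equation}\label{fG}
|Dg(z)|\le C(1+|z|)^\alpha,\qquad |D^2g(z)|+|D^3g(z)|\le C,
\end{equation}
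for all $z\in\C$. Let $m\ge7$ and $\varphi\in H^m(\R^N)$.
\begin{enumerate}[{\rm(i)}]
\item\label{eGrow1} If $\Tma<\infty$, then $\|u(t)\|_{L^2}+\|u(t)\|_{L^p}$ is unbounded on $[0,\Tma)$ for every $p\ge2$ such that $p>N\alpha/2$.
\item\label{eGrow2} Let $g(z)=f(|z|^2)z$ with $f$ real valued. If $f$ is bounded below and $\alpha<\frac4{N-2}$, or if $\alpha<\frac4N$, then $\Tma=\infty$.
\end{enumerate}
\end{thm}

For instance, in dimensions $12$ and $13$ all smooth solutions are global when $g(u)=(1+|u|^2)^{\alpha/2}u$ with $0\le\alpha<\frac4{N-2}$, and for the saturable nonlinearities $g(u)=\pm|u|^2u/(1+|u|^2)$. The equation of Theorem~\ref{eMain}~\eqref{eMain2} conserves the energy $\int(|\nabla u|^2+G(u))$. It is not gauge invariant, and we make no claim about nonlinearities of the form $f(|u|^2)u$ when $N\ge14$.

In both parts of Theorem~\ref{eMain} we estimate time derivatives, and recover spatial information from the equation. This technique comes from the $H^2$ theory of Kato~\cite{Kato} and, in the critical case, of Cazenave, Fang and Han~\cite{CFH}. Fractional time derivatives were used for the same purpose by Pecher~\cite{Pec}. The dimension $14$ arises in the following way. Set
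\begin{equation}\label{fNu}
\nu=\frac{N-2}2.
\end{equation}
A solution with $\sigma$ time derivatives in $L^{2N/(N-2)}$ has the integrability of $|x|^{-a}$, where $a=\nu-2\sigma$. We show that $\sigma$ can be increased as long as $(\sigma-1)a<2$, and this inequality holds for all $\sigma\ge1$ exactly when $N\le13$. If $N\ge14$, we choose $\sigma$ so that $(\sigma-1)a=2$ and construct a solution with a singularity of size $|x|^{-a}$.

From Tao~\cite{Tao} we borrow the idea of adding truncated free waves at frequencies $\lambda_{j+1}=\lambda_j^c$, and of defining the nonlinearity by inverting each wave near its peak. His solution is explicit, which is made possible by the strong Huygens principle and by a free wave whose range omits a quadrant. These tools are not available here: each new wave passes through values at which the nonlinearity is already defined, and this produces unwanted source terms. We control them by a pointwise, scale invariant estimate of time differences of radial solutions (Lemma~\ref{eDuh}), and we obtain the solution and the nonlinearity together, by a fixed-point argument.

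Section~\ref{sPre} contains the notation and some general estimates. The a priori bound for $N\le13$ is proved in Section~\ref{sReg}. Sections~\ref{sRad} to~\ref{sErr} deal with the case $N\ge14$, and the theorems are proved in Section~\ref{sProof}. The proof of a composition estimate (Lemma~\ref{eComp}) is given in the appendix.

\section{Notation and preliminary results}\label{sPre}

We write $p'$ for the conjugate of an exponent $p$, and $2^*=\frac{2N}{N-2}$, so that $N/2^*=\nu$ and $N/(2^*)'=\nu+2$. For a function of time, we set $u^h(t)=u(t+h)$ and $\delta_hu=u^h-u$. Estimates of differences are understood to hold wherever these are defined.

Given a bounded function $\phi$ on $\R$, we denote by $(\phi_n)_{n\ge0}$ its inhomogeneous Littlewood--Paley decomposition. Recall Bernstein's inequality $\|\phi_n'\|_{L^\infty}\le C2^n\|\phi_n\|_{L^\infty}$. The following properties of H\"older--Zygmund spaces are classical consequences of the inequalities of Marchaud and Jackson, see \cite[Chapters~2 and~7]{DL}.

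\begin{lem}\label{eZyg}
Let $I$ be an interval, $E$ a Banach space, $k$ an integer, $0<\sigma<k$ and $h_0>0$. Suppose $\phi\in C(I,E)$ satisfies $\|\phi\|\le K$, and $\|\delta_h^k\phi\|\le Kh^\sigma$ for $0<h\le h_0$. If $j\ge0$ is an integer, $0\le\theta\le1$ and $j+\theta<\sigma$, then
\[
\|\phi^{(j)}\|+h^{-\theta}\|\delta_h\phi^{(j)}\|\le CK.
\]
If $I=\R$, then also $\phi=\sum_n\phi_n$ and $\|\phi_n\|\le CK2^{-n\sigma}$. The constant $C$ is independent of $\phi$ and $K$.
\end{lem}

We denote by $\psi$ a smooth, radial, nonnegative function of integral $1$ supported in the unit ball (of $\R^N$ or of the plane), and by $\psi_\ell$ the corresponding mollifier at scale $\ell$. Let $N\ge3$, let $\mathcal E$ be the fundamental solution of $\Delta$, and set $K_\ell=\mathcal E-\psi_\ell\star\mathcal E$. By the mean value property, $K_\ell$ is supported in $\{|x|\le\ell\}$. Thus
\begin{equation}\label{fEll}
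\phi=\psi_\ell\star\phi+K_\ell\star\Delta\phi,\qquad \|K_\ell\|_{L^{q'}}=C_q\,\ell^{2-\frac Nq}\quad\text{for }\tfrac N2<q\le\infty.
\end{equation}

The next lemma is a form of the usual estimate based on dispersion.

\begin{lem}\label{eLin}
Let $N\ge4$, $0<S\le T<\infty$, $2<\rho<2^*$ and $\frac1q=1-\frac2\rho$. Let $L$ and $V(t,x)$ be $\R$-linear maps of $\C$, with $\|V\|_{L^\infty((0,S),L^q)}\le M$. If $v\in C([0,S),H^1(\R^N))$ satisfies
\begin{equation}\label{fLin}
iv_t+\Delta v=Lv+Vv+R,
\end{equation}
then
\[
\|v\|_{L^\infty((0,S),L^2\cap L^\rho)}\le C\bigl(\|v(0)\|_{H^1}+\|R\|_{L^\infty((0,S),L^{\rho'})}\bigr),
\]
where $C$ depends only on $N,\rho,L,M$ and $T$.
\end{lem}

\begin{proof}
Consider first $iv_t+\Delta v=Lv$ as a system for the real and imaginary parts of $v$. Its propagator is the Fourier multiplier $e^{ct}e^{tB(\xi)}$, where $c\in\R$ and $B(\xi)=-|\xi|^2J+B_0$. Here $J$ is the rotation of angle $\pi/2$ and $B_0$ is a constant real matrix of trace zero. We have
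\[
e^{tB}=\cos(t\omega)+\omega^{-1}\sin(t\omega)B,\qquad \omega^2=\det B=|\xi|^4+c_1|\xi|^2+c_0.
\]
For large $|\xi|$, both $\omega-|\xi|^2$ and $\omega^{-1}B$ are symbols of order $0$. Hence $e^{tB}=e^{it|\xi|^2}m_++e^{-it|\xi|^2}m_-$, where $m_\pm$ are symbols of order $0$, uniformly for $0\le t\le T$. By Mikhlin's theorem and the dispersive estimate, the propagator is bounded on $H^1$ and maps $L^{\rho'}$ to $L^\rho$ with norm at most $Ct^{-\frac N{2q}}$. Therefore the solution of \eqref{fLin} satisfies
\[
\|v(t)\|_{L^\rho}\le C\|v(0)\|_{H^1}+C\int_0^t(t-s)^{-\frac N{2q}}\bigl(M\|v(s)\|_{L^\rho}+\|R(s)\|_{L^{\rho'}}\bigr)\,ds.
\]
Since $N<2q$, the $L^\rho$ estimate follows from the singular Gronwall lemma \cite[Lemma~7.1.1]{Hen}. The $L^2$ estimate then follows from the inequality $\frac d{dt}\|v\|_{L^2}^2\le C\|v\|_{L^2}^2+2\|Vv+R\|_{L^{\rho'}}\|v\|_{L^\rho}$.
\end{proof}

Finally, we will need to know that a high order difference of $g(B\phi)$, for large $B$, is governed by the first derivative of $\phi$.

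\begin{lem}\label{eComp}
Let $\sigma\ge2$, $k=\lfloor\sigma\rfloor+1$ and $M,K\ge1$. Suppose $|D^ng|\le M$ for $1\le n\le k$, and let $\phi\in C(\R,\C)$ satisfy $|\phi|\le M$ and $|\delta_h^k\phi|\le Mh^\sigma$ for all $h>0$. If $B\ge1$, $0<\eta\le1$ and $\xi:=B\eta\le K$, then
\[
|\delta_\eta^k[g(B\phi)](s)|\le C\bigl(\xi|\phi'(s')|\bigr)^k+C_KB^{-\frac12}\xi^\sigma
\]
whenever $s\le s'\le s+k\eta$. Here $C$ depends only on $\sigma,M$, and $C_K$ only on $\sigma,M,K$.
\end{lem}

\section{A priori estimates for $N\le13$}\label{sReg}

The goal of this section is the following bound.

\begin{prop}\label{eReg}
Let $N$, $\alpha$ and $g$ be as in Theorem~$\ref{eGrow}$. Let $T<\infty$ and let $u\in C([0,T),H^7(\R^N))$ be a solution of \eqref{NLS}. If $u$ is bounded in $L^2\cap L^p$ for some $p\ge2$ with $p>N\alpha/2$, then $u\in L^\infty((0,T)\times\R^N)$.
\end{prop}

\begin{proof}
Since $N\le13$, multiplication by an element of $H^7$ preserves $H^j$ for $0\le j\le7$, and $H^5\cdot H^5\subset H^3$. It follows from the equation that $u\in C^j([0,T),H^{7-2j})$ for $j\le3$. We set $L=Dg(0)$, $V=Dg(u)-L$ and $\Gamma=\min\{|u|,|u|^\alpha\}$. By \eqref{fG},
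\begin{equation}\label{fV}
|V|\le C\Gamma,\qquad |g(u)|\le C(1+\Gamma)|u|,\qquad \Gamma^q\le|u|^{\max\{2,\alpha q\}}\quad(q\ge2).
\end{equation}
In particular, $\Gamma$ is bounded in $L^q$ for all $q>N/2$ close to $N/2$.

We consider functions which may depend on a parameter $h\in(0,T/4]$. Given $0\le\kappa<N/2$, we write $v\in\Lc(\kappa)$ if $\|v(t)\|_{L^q}$ is bounded, uniformly in $t$ and $h$, for every $q\ge2$ such that $N/q>\kappa$. Let $v_i\in\Lc(\kappa_i)$ and $\theta_i\ge0$ with $\sum\theta_i\ge2$. We call $\sum\theta_i\kappa_i$ the \emph{index} of the product $\prod|v_i|^{\theta_i}$. If the index is less than $\nu+2$, then by H\"older's inequality the product is bounded in $L^{\rho'}$ for all $\rho<2^*$ close to $2^*$. Lemma~\ref{eLin} therefore yields the following property.
\begin{itemize}
\item[(P)] If $v$ solves \eqref{fLin}, if $v(0)$ is bounded in $H^1$, and if $|R|$ is bounded by a finite sum of such products of index less than $\nu+2$, then $v\in\Lc(\nu)$.
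\end{itemize}
The argument has four steps.

\Step1 The function $u_t$ solves \eqref{fLin} with $R=0$. Thus $u_t\in\Lc(\nu)$, and so $u$ and $h^{-1}\delta_hu$ belong to $\Lc(\nu)$. We may then define
\[
\sigma=\sup\{s\in[1,3];\ h^{-s}\delta_h^3u\in\Lc(\nu)\},\qquad a=\nu-2\sigma.
\]

\Step2 We prove that $u$ is bounded in $L^b$ if $2^*\le b\le\infty$ and $N/b>a$. Choose $s<\sigma$ and $2\le\rho<2^*$ such that $\kappa:=N/\rho-N/b<2s$, then $\gamma>1/2$ such that $\gamma\kappa<s$. Fix $q>N/2$ such that $\Gamma$ is bounded in $L^q$. Let $T/2\le S<T$ and
\[
M=\sup_{0\le t\le S}\|u(t)\|_{L^b}<\infty.
\]
Fix $t\in[0,S]$ and $0<h_0\le\min\{1,T/12\}$. We consider $0<|h|\le h_0$, with a sign chosen so that $t+3h\in[0,S]$ for all these $h$. Given $\vartheta\in C_c^\infty((0,1))$ of integral $1$, set
\[
u_h=\int_0^1\vartheta(\tau)\bigl[3u(t+h\tau)-3u(t+2h\tau)+u(t+3h\tau)\bigr]\,d\tau.
\]
The bracket equals $u(t)+\delta^3_{h\tau}u(t)$, so that $\|u_h-u(t)\|_{L^\rho}\le C|h|^s$. To estimate $\Delta u_h$, we write $\Delta u=-iu_t+g(u)$ and integrate the first term by parts in $\tau$. With $\ell=|h|^\gamma$, we deduce from \eqref{fEll}, \eqref{fV} and Young's inequality that
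\[
\|K_\ell\star\Delta u_h\|_{L^b}+\|K_\ell\star\Delta u_{h/2}\|_{L^b}\le C\bigl(\ell^2|h|^{-1}+\ell^{2-\frac Nq}\bigr)M.
\]
Moreover, $\|\psi_\ell\star\phi\|_{L^b}\le C\ell^{-\kappa}\|\phi\|_{L^\rho}$. It follows from \eqref{fEll} that, for some $c>0$,
\[
\|u_h-u_{h/2}\|_{L^b}\le C|h|^c(1+M),\qquad \|u_h\|_{L^b}\le C|h|^{-\gamma\kappa}+C|h|^cM.
\]
Summing over $|h|=2^{-n}h_0$ and taking the supremum in $t$, we obtain $M\le Ch_0^{-\gamma\kappa}+Ch_0^cM$, with $C$ independent of $S$ and $h_0$. The claim follows by choosing $h_0$ small.

If $a<0$, we take $b=\infty$ and the proposition is proved. We now suppose $a\ge0$ and derive a contradiction. Note that $\sigma\le\nu/2<3$.

\Step3 We prove that $\sigma\ge2$ and $u_{tt}\in\Lc(a+4)$. By Step~2, $u\in\Lc(a)$, so that $V\in\Lc(\alpha a)$ by \eqref{fV}. Let $0\le s<\sigma$ and $q\ge2$ with $N/q>a+2s$. Since $a+2s=(1-\frac s\sigma)a+\frac s\sigma\nu$, H\"older's inequality and the definition of $\sigma$ give $\|\delta_h^3u\|_{L^q}\le Ch^{s'}$ for some $s'>s$. Thus, by Lemma~\ref{eZyg},
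\begin{equation}\label{fInt}
\partial_t^ju\in\Lc(a+2j),\qquad h^{-\theta}\delta_h\partial_t^ju\in\Lc(a+2j+2\theta),
\end{equation}
if $0\le\theta\le1$ and $j+\theta<\sigma$. Using Step~1 when $\sigma=1$, we see that in all cases $u_t$ and $h^{-1}\delta_hu$ belong to $\Lc(a+2)$. If $\sigma>2$ there is nothing more to prove, so we suppose $\sigma\le2$.

Given $0<\theta\le1$, the function $v=h^{-\theta}\delta_hu_t$ solves \eqref{fLin} with $R=h^{-\theta}(\delta_hV)u_t^h$, and $v(0)$ is bounded in $H^1$. Since $D^2g$ is bounded,
\begin{equation}\label{fdV}
h^{-\theta}|\delta_hV|\le C|h^{-1}\delta_hu|^\theta(|V|+|V^h|)^{1-\theta}.
\end{equation}
Hence $|R|$ is bounded by a product of index $(1+\theta)(a+2)+(1-\theta)\alpha a$. At $\theta=\theta_0:=\sigma-1$, this number equals $\nu+[\theta_0+(1-\theta_0)\alpha]a$. We claim that
\begin{equation}\label{fNum}
[\theta_0+(1-\theta_0)\alpha]\,a<2.
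\end{equation}
If $N\le9$, then $a\le3/2$ and \eqref{fNum} is clear. Otherwise we use $\alpha\le\frac2{\nu-1}$ and $a=\nu-2-2\theta_0$, which reduce \eqref{fNum} to
\[
2(\nu-3)\theta_0^2-[(\nu-2)(\nu-3)-4]\theta_0+2>0.
\]
For $N=10,11,12,13$, the left-hand side is respectively
\[
2\theta_0^2+2\theta_0+2,\quad 3\theta_0^2+\tfrac14\theta_0+2,\quad 4\theta_0^2-2\theta_0+2,\quad 5\theta_0^2-\tfrac{19}4\theta_0+2,
\]
and each discriminant is negative. This proves \eqref{fNum}.

By (P), $h^{-\theta}\delta_hu_t\in\Lc(\nu)$ for all $\theta\in(0,1]$ close to $\theta_0$, and then $h^{-1-\theta}\delta_h^3u\in\Lc(\nu)$. If $\sigma<2$, this contradicts the definition of $\sigma$. Therefore $\sigma=2$. Taking $\theta=1$ and letting $h\to0$, we obtain $u_{tt}\in\Lc(\nu)=\Lc(a+4)$.

\Step4 Let $\sigma-2<\theta<1$. The function $u_{tt}$ solves \eqref{fLin} with $R=D^2g(u)(u_t,u_t)$. We use \eqref{fdV} and the inequality $|\delta_hD^2g(u)|\le C|\delta_hu|^\theta$. They show that $v=h^{-\theta}\delta_hu_{tt}$ solves \eqref{fLin} with
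\begin{multline*}
|R|\le C|h^{-1}\delta_hu|^\theta(|V|+|V^h|)^{1-\theta}|u_{tt}^h|+C|h^{-1}\delta_hu|^\theta|u_t^h|^2\\
+C(|u_t|+|u_t^h|)\,|h^{-\theta}\delta_hu_t|.
\end{multline*}
Moreover, $v(0)$ is bounded in $H^1$. Since $1+\theta<\sigma$, \eqref{fInt} applies to the last factor. As $\theta\downarrow\sigma-2$, the indices of the three products tend to limits which are at most $2a+2\sigma$, $\sigma a+2\sigma$ and $2a+2\sigma$. The largest of these is
\[
\sigma a+2\sigma=\nu+(\sigma-1)(\nu-2\sigma)\le\nu+\frac{(\nu-2)^2}8<\nu+2,
\]
because $4\le\nu<6$. By (P), $h^{-\theta}\delta_hu_{tt}\in\Lc(\nu)$ for some $\theta>\sigma-2$. Thus $h^{-2-\theta}\delta_h^3u\in\Lc(\nu)$, which contradicts the definition of $\sigma$.
\end{proof}

\section{Estimates of radial solutions}\label{sRad}

In Sections~\ref{sRad} to~\ref{sErr} we suppose $N\ge14$, that is, $\nu\ge6$. We let $a\in(0,2]$ be the smaller root of $a^2-(\nu-2)a+4=0$, and we set $\sigma=1+2/a$ and $k=\lfloor\sigma\rfloor+1$. Then
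\begin{equation}\label{fExp}
\sigma\ge2,\qquad \nu=a+2\sigma,\qquad \sigma(a+2)=\nu+2.
\end{equation}
(If $N=14$, then $a=\sigma=2$.) Radial functions are regarded as functions of $(t,r)$ with $r=|x|$. We denote by $X$ the space of $v\in C(\R\times(0,\infty))$ such that
\[
\|v\|_X=\sup_{t,r}r^a|v|+\sup_{t,r,\,h>0}h^{-\sigma}r^\nu|\delta_h^kv|+\|r^{a+2}(iv_t+\Delta v)\|_{L^\infty}<\infty,
\]
the derivatives being taken in the sense of distributions in $\{x\ne0\}$. By \eqref{fExp}, this norm is invariant under $v\mapsto\lambda^av(\lambda^2t,\lambda r)$.

\begin{lem}\label{eX}
If $v\in X$, then $v$ is of class $C^1$ and
\[
r^{a+2}|v_t|+r^{a+1}|v_r|\le C\|v\|_X.
\]
If $0<r_1<r_2$, then $v_t$ and $v_r$ are H\"older continuous of exponent $1/3$ on $\R\times[r_1,r_2]$, with constant $C(r_1,r_2)\|v\|_X$.
\end{lem}

\begin{proof}
By scaling, it suffices to consider $\|v\|_X=1$ and $r$ in a fixed compact interval. Lemma~\ref{eZyg} gives $|v_t|\le C$ and $|\delta_hv_t|\le Ch^{1/2}$. Hence $v$ and $(r^{N-1}v_r)_r$ are bounded, so that $v(t,\cdot)$ is bounded in $W^{2,\infty}$. In particular, $v$ is Lipschitz in $(t,r)$. Each of $v_t$, $v_r$ differs by $O(h^{1/2})$ from the corresponding difference quotient of step $h$, which has Lipschitz constant $O(1/h)$. For two points at a small distance $d$, we choose $h=d^{2/3}$.
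\end{proof}

We now set
\[
\Dc H(t)=-i\int_{-\infty}^te^{i(t-s)\Delta}H(s)\,ds,\qquad [H]=\sup_{h>0}h^{-\sigma}\int_0^\infty\sup_t|\delta_h^kH(t,r)|\,r^{\nu+1}dr.
\]

\begin{lem}\label{eDuh}
Let $H\in C(\R\times(0,\infty))$ be bounded. If $H$ vanishes for $r\ge R$ and for $t$ sufficiently negative, then
\[
\|\Dc H\|_X\le C\bigl([H]+R^{a+2}\|H\|_{L^\infty}\bigr).
\]
\end{lem}

\begin{proof}
By scaling, we may suppose $R=1$. Let $v=\Dc H$ and $K=[H]+\|H\|_{L^\infty}$. Since $iv_t+\Delta v=H$, the third term of $\|v\|_X$ is at most $K$. Integrating the kernel of $e^{it\Delta}$ over spheres gives the classical formula
\[
e^{it\Delta}\phi(r)=\frac{i^{-\nu-1}}{2t\,r^\nu}\int_0^\infty e^{i\frac{r^2+\varrho^2}{4t}}J_\nu\Bigl(\frac{r\varrho}{2t}\Bigr)\phi(\varrho)\,\varrho^{\nu+1}d\varrho
\]
for radial $\phi$ and $t>0$. The Bessel function satisfies $|J_\nu(z)|\le C\min\{z,z^{-1/2}\}$. Thus $\int_0^\infty|J_\nu(r\varrho/2t)|\,dt/t$ is finite, and it is independent of $r$ and $\varrho$. It follows that $v$ is continuous for $r>0$, by dominated convergence, and that
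\[
r^\nu|v(t,r)|\le C\int_0^\infty\sup_s|H(s,\varrho)|\,\varrho^{\nu+1}d\varrho\le CK.
\]
As $\Dc$ commutes with $\delta_h$, we obtain in the same way $r^\nu|\delta_h^kv|\le CKh^\sigma$.

It remains to estimate $r^a|v|$. Let $v_n$, $H_n$ be the Littlewood--Paley pieces in time. By Lemma~\ref{eZyg},
\begin{equation}\label{fvn}
|v_n|\le CK2^{-n\sigma}r^{-\nu}.
\end{equation}
Let $\widetilde v_n$ be a mollification of $v_n$ in $x$, which is bounded by \eqref{fvn}. We apply \eqref{fEll}, the equation $\Delta v_n=-i\partial_tv_n+H_n$ and Bernstein's inequality, and we obtain
\[
\|\widetilde v_n\|_{L^\infty}\le CK2^{-n\sigma}\ell^{-\nu}+C\ell^2\bigl(2^n\|\widetilde v_n\|_{L^\infty}+K\bigr).
\]
We choose $\ell=c2^{-n/2}$ with $c$ small and remove the mollification. This yields $|v_n|\le CK2^{na/2}$. Using this bound when $2^nr^2\le1$ and \eqref{fvn} otherwise, we conclude that $|v|\le CKr^{-a}$.
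\end{proof}

\section{The approximate solution}\label{sApp}

Our building block is the Gaussian solution of the free equation,
\[
W(s,y)=\Omega(s,y^2),\qquad \Omega(s,\tau)=(1+4is)^{-\frac N2}\exp\Bigl(-\frac\tau{1+4is}\Bigr),
\]
where $y$ is the radial variable.

\begin{lem}\label{eGauss}
Each derivative of $W$, as a function on $\R\times\R^N$, is bounded by a constant times $(1+|s|+y)^{-\nu-1}$. Moreover,
\begin{equation}\label{fGauss}
y^{a+2}|W_s|\le C\,(y^a|W|)^{\frac35}.
\end{equation}
\end{lem}

\begin{proof}
Let $q=y/|1+4is|$, so that $|W|=|1+4is|^{-\nu-1}e^{-q^2}$. Each derivative of $W$ is bounded by $|W|$ times a polynomial in $q$, which gives the first statement. In particular, $|W_s|\le C(1+q^2)|W|$. Since $\nu+1\ge a+5$ by \eqref{fExp}, we have $y^{a+5}|W|\le q^{a+5}e^{-q^2}$. Hence
\[
y^{a+2}|W_s|\le C(1+q^2)(y^{a+5}|W|)^{\frac25}(y^a|W|)^{\frac35}\le C(y^a|W|)^{\frac35}.\qedhere
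\]
\end{proof}

We write $P=(s,\tau)\in\R^2$. The differential $\Lambda=D\Omega(0)$ is given by $\Lambda P=-2iNs-\tau$, so that $|P|\le|\Lambda P|\le2N|P|$. We fix $d_0\in(0,1)$ such that
\begin{equation}\label{fQ}
|D\Omega-\Lambda|\le\tfrac14\quad\text{and}\quad|\Omega|\ge\tfrac12\qquad\text{on }Q:=\{|P|\le d_0\}.
\end{equation}
On $\{\tau\ge0\}$, the function $|\Omega|$ is less than $1$ except at the origin and tends to $0$ at infinity. Thus we may fix $d_1\in(0,d_0/4)$ such that
\begin{equation}\label{fOut}
|\Omega|\le1-2d_1\qquad\text{on }\{\tau\ge0\}\setminus Q.
\end{equation}
We set $d_2=d_1/(8N+4)$. We fix a radial function $\chi\in C_c^\infty(\R\times\R^N)$, equal to $1$ near the origin and supported in $\{|s|+y\le d_2\}$.

The construction depends on two parameters $\eps$ and $\lambda_0$. We always suppose that $\eps>0$ is sufficiently small in terms of $N$, and then that $\lambda_0$ is sufficiently large in terms of $N$ and $\eps$. From now on, constants depend only on $N$ and on their subscripts. We denote by $o(1)$ any quantity which tends to $0$ as $\lambda_0\to\infty$ for fixed $\eps$, uniformly in all other variables. We set
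\[
\beta=\eps^{\frac35},\qquad y_0=\beta^{\frac1{a+2}},\qquad y_1=\beta^{-1},
\]
and we define
\begin{equation}\label{fLam}
A_j=\lambda_j^a,\qquad \lambda_{j+1}^2=A_j\lambda_j^2,\qquad\text{so that}\qquad\lambda_{j+1}^{2\sigma}=\lambda_j^{\nu+2},
\end{equation}
for $j\ge0$. Note that $\lambda_j/\lambda_{j+1}=o(1)$ and $A_j/A_{j+1}=o(1)$. Finally, let
\begin{gather*}
w_0=A_0W(\lambda_0^2t,\lambda_0r),\qquad w_{j+1}=A_{j+1}W(\lambda_{j+1}^2t,\lambda_{j+1}r)\,\chi(\lambda_j\lambda_{j+1}t,\lambda_jr),\\
F_j=(i\partial_t+\Delta)w_{j+1},\qquad w=\sum_{j\ge0}w_j,\qquad F=\sum_{j\ge0}F_j.
\end{gather*}
The functions $w_{j+1}$ and $F_j$ are supported in
\[
\Sigma_j=\{(t,r);\ |(\lambda_j^2t,\lambda_j^2r^2)|\le d_2\}\subset\{|t|<1,\ \lambda_jr<1\}.
\]

\begin{lem}\label{eApp}
The following properties hold.
\begin{enumerate}[{\rm(i)}]
\item\label{eApp1} $|\partial_t^m\partial_r^lF_j|\le C_{m,l}\lambda_{j+1}^{2m+l}$. Moreover, $|F|\le C$, $\|w\|_X\le C$ and $w=w_0+\Dc F$.
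\item\label{eApp2} If $\lambda_jr\notin[y_0,y_1]$ for all $j$, then $r^{a+2}|w_t|\le C\beta$.
\item\label{eApp3} The function $A_j^{-1}w(\lambda_j^{-2}s,\lambda_j^{-1}y)-W(s,y)$ and its derivatives of order at most $2$ are $o(1)$ on $\R\times[y_0/2,y_1]$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mu=\lambda_j/\lambda_{j+1}$. In the variables $(s,y)=(\lambda_{j+1}^2t,\lambda_{j+1}r)$, we have $w_{j+1}=A_{j+1}W(s,y)\chi(\mu s,\mu y)$. Lemma~\ref{eGauss} therefore gives, for all $j\ge0$,
\begin{equation}\label{fwj}
|\partial_t^m\partial_r^lw_j|\le C_{m,l}\lambda_j^{a+2m+l}(1+\lambda_jr)^{-\nu-1}.
\end{equation}
In each term of $F_j$, at least one derivative falls on $\chi$. This produces a factor $\mu$ and restricts to the region $|s|+y\ge c/\mu$, where the derivatives of $W$ are $O(\mu^{\nu+1})$. Since $\lambda_{j+1}^{a+2}\mu^{\nu+2}=1$ by \eqref{fExp} and \eqref{fLam}, the estimate of $F_j$ follows. The $F_j$ have disjoint supports because $\chi=1$ near the origin, so that $|F|\le C$. We have $w_{j+1}=\Dc F_j$, and $\sum F_j$ converges in $L^1(\R,L^2)$. Hence $w=w_0+\Dc F$.

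Next, set $y=\lambda_jr$. It follows from \eqref{fwj} and $\min\{1,h\lambda_j^2\}^k\le(h\lambda_j^2)^\sigma$ that
\[
r^a|w_j|+h^{-\sigma}r^\nu|\delta_h^kw_j|\le C\min\{y^a,y^{-1}\},\qquad r^{a+2}|\partial_tw_j|\le C\min\{y^{a+2},y^{-1}\}.
\]
Summing in $j$, we obtain $\|w\|_X\le C$ and property~\eqref{eApp2}.

In \eqref{eApp3}, the contribution of $w_i$ with $i\ne j$ is at most $C_\eps\min\{(\lambda_i/\lambda_j)^a,\lambda_j/\lambda_i\}$, by \eqref{fwj} and $a+4\le\nu$. The error due to the cutoff in $w_j$, for $j\ge1$, is at most $C(\lambda_{j-1}/\lambda_j)^{\nu+1}$. The sum of these terms is $o(1)$.
\end{proof}

\section{Construction of the nonlinearity}\label{sNon}

We look for a solution $u=w+v$, with $v$ in the set
\[
\Kc=\{v\in X;\ \|v\|_X\le\eps\text{ and }v=0\text{ for }t\le-1\}.
\]
We equip $\Kc$ with the topology of locally uniform convergence on $\R\times(0,\infty)$. It is nonempty, convex and closed, hence compact by Lemma~\ref{eX} and Ascoli's theorem. Given $v\in\Kc$ and $u=w+v$, we define $E_j$ by
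\begin{equation}\label{fE}
u(\lambda_j^{-2}s,\lambda_j^{-1}y)=A_j\,[W(s,y)+E_j(s,y)].
\end{equation}
By the scale invariance of $X$, Lemma~\ref{eX} and Lemma~\ref{eApp}~\eqref{eApp3},
\begin{equation}\label{fEb}
y^a|E_j|\le2\eps,\qquad y^{a+2}|\partial_sE_j|+y^{a+1}|\partial_yE_j|\le C\eps
\end{equation}
on $\R\times[y_0/2,y_1]$. Moreover, $DE_j$ is H\"older continuous there, with exponent $1/3$ and constant $C_\eps$. We also note that $\eps y^{-a}\le\eps^{2/5}$ for $y\ge y_0$.

In this section, we express $F_j$ approximately as a function of $u$. The Hamiltonian structure forces an additional term, which is absorbed by a small corrector $\widetilde w_j$.

\begin{prop}\label{eNon}
To each $v\in\Kc$ and $j\ge0$ one can associate $G_j\in C_c^\infty(\C,\R)$ and $\widetilde w_j\in C_c^\infty(\R\times(0,\infty))$ such that, with
\[
g_j=\partial G_j/\partial\overline z,\qquad\widetilde F_j=F_j+(i\partial_t+\Delta)\widetilde w_j,
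\]
the following properties hold.
\begin{enumerate}[{\rm(i)}]
\item\label{eNon1} $G_j$ is supported in $\{A_j/2\le|z|\le2A_j\}$ and $|D^nG_j|\le C_{\eps,n}$ for all $n\ge0$. In addition, $|D^ng_j|\le C$ for $0\le n\le k$.
\item\label{eNon2} $\widetilde w_j$ is supported in $\Sigma_j\cap\{\lambda_jr\ge y_0/2\}$ and $\|\widetilde w_j\|_X\le C_\eps A_j^{-1}$. In addition, $|\partial_t^m\widetilde F_j|\le C\lambda_{j+1}^{2m}$ for $0\le m\le k$.
\item\label{eNon3} If $y_0\le\lambda_jr\le y_1$, then $|g_j(u(t,r))-\widetilde F_j(t,r)|\le C_\eps A_j^{-1/6}$ for all $t\in\R$.
\item\label{eNon4} The map $v\mapsto g_j$ is continuous from $\Kc$ to $L^\infty(\C)$.
\end{enumerate}
\end{prop}

\begin{proof}
We fix $j$, write $A=A_j$, and use the variables $s=\lambda_j^2t$, $y=\lambda_jr$, $\tau=y^2$. Let $\zeta\in C^\infty(\R)$ be equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$.

\Step1 Inversion of $u$ near the peak of $w_j$. We define on $Q$
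\[
U(s,\tau)=\Omega(s,\tau)+\zeta(\tau/y_0^2)E_j(s,\sqrt\tau),
\]
the last term being $0$ for $\tau\le y_0^2/2$. By \eqref{fEb}, $|DU-D\Omega|\le C\eps y_0^{-a-2}=C\eps^{2/5}$. Thus $|DU-\Lambda|\le1/2$ by \eqref{fQ}, so that
\begin{equation}\label{fBi}
\tfrac12|P-P'|\le|U(P)-U(P')|\le(2N+1)|P-P'|,\qquad U(0)=1.
\end{equation}
If $|z-1|\le d_0/2$, then $P\mapsto P-\Lambda^{-1}(U(P)-z)$ is a contraction of $Q$ into itself. Hence $U$ has an inverse $Z=(Z_1,Z_2)$ on this disc. We have $|DZ|\le2$, and $DZ$ is H\"older continuous with exponent $1/3$ and constant $C_\eps$.

On $\{|z-1|\le d_1\}$ we set $Z^*=\psi_{1/A}\star Z$. Since $\psi$ is even,
\begin{equation}\label{fZ}
|Z^*-Z|\le C_\eps A^{-\frac43},\qquad |D^nZ^*|\le C_nA^{n-1}\quad(n\ge1).
\end{equation}
Let $b=\partial Z_1/\partial\overline z$ and $b^*=\partial Z_1^*/\partial\overline z=\psi_{1/A}\star b$. Then
\begin{equation}\label{fb}
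|b^*-b|\le C_\eps A^{-\frac13},\qquad|D^nb^*|\le C_{\eps,n}A^{n-\frac13}\quad(n\ge1).
\end{equation}
Differentiating the identity $Z_1(U(s,\tau))=s$ in $s$, we obtain $|b|=\frac12|\nabla Z_1|\ge\frac1{4N+2}$. Therefore $|b^*|\ge\frac1{8N+4}$.

\Step2 An approximate primitive of the source term. Let
\[
f(s,\tau)=\zeta(\tau/y_0^2)\,F_j(\lambda_j^{-2}s,\lambda_j^{-1}\sqrt\tau),
\]
which is supported in $\Sigma=\{|P|\le d_2,\ \tau\ge y_0^2/2\}$. We have $\partial_\tau=(2y)^{-1}\partial_y$ and $y_0^{-1}\le A^{1/2}$. Hence Lemma~\ref{eApp}~\eqref{eApp1} gives
\begin{equation}\label{ff}
|D^nf|\le C_nA^n\qquad(n\ge0).
\end{equation}
We denote by $\Oc(\kappa)$ any smooth function supported in $\Sigma$ whose derivatives $\partial_s^m\partial_\tau^l$ are bounded by $C_{\eps,m,l}\,\kappa A^{m+l/2}$. Set $\mu=A^{-1/2}$, $S=s/\mu$ and $\Theta=\mu+4iS$. Using $\lambda_{j+1}^{a+2}\mu^{\nu+2}=1$, we compute
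\[
f=\zeta(y^2/y_0^2)\Bigl[i\chi_S-\frac{4y}\Theta\chi_y+\mu\Delta_y\chi\Bigr]\Theta^{-\nu-1}\exp\Bigl(-\frac{y^2}{\mu\Theta}\Bigr),
\]
where $\chi=\chi(S,y)$ and $\Delta_y$ is the radial Laplacian of $\R^N$.

The exponential has modulus $\exp(-y^2/|\Theta|^2)$. Since $y\ge y_0/2$ and $|\Theta|\le C$ on the support, it absorbs any power of $\Theta$. When the operators $A^{-1}\partial_s=\mu\partial_S$ and $\mu\partial_y$ act on the exponential, they multiply it by $4iy^2/\Theta^2$ and $-2y/\Theta$ respectively. When they act on any other factor, they produce a factor $\mu$. It follows that the function $p=\Theta^2f/(4iy^2)$ satisfies
\begin{equation}\label{fp}
p=\Oc(1),\qquad A^{-1}p_s=f+\Oc(A^{-\frac12}),\qquad A^{-1}(i\partial_s+\Delta_y)p=\Oc(A^{-\frac12}).
\end{equation}

\Step3 The function $G_j$. We set
\[
G_j(Az)=2\operatorname{Re}\frac{p(Z^*(z))}{b^*(z)}\quad\text{if }|z-1|\le d_1,\qquad G_j(Az)=0\quad\text{otherwise}.
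\]
If $d_1/2\le|z-1|\le d_1$, then $|Z(z)|\ge2d_2$ by \eqref{fBi}, so that $p(Z^*(z))=0$. Thus $G_j$ is smooth and has the required support. Let us call $A^{-n}D_z^n$ a \emph{scaled derivative}. By \eqref{fZ}, \eqref{ff} and the chain rule, the scaled derivatives of $f(Z^*)$ are bounded by $C_n$, and those of $\Oc(\kappa)(Z^*)$ by $C_{\eps,n}\kappa$. Since
\[
A^{-1}\frac{\partial}{\partial\overline z}\,p(Z^*)=b^*A^{-1}p_s(Z^*)+\frac{\partial Z_2^*}{\partial\overline z}A^{-1}p_\tau(Z^*),
\]
and similarly with $\overline p$ in place of $p$, we deduce from \eqref{fb} and \eqref{fp} that
\begin{equation}\label{fgj}
g_j(Az)=f(Z^*(z))+\frac{b^*(z)}{\overline{b^*(z)}}\,\overline f(Z^*(z))+\mathcal R(z).
\end{equation}
Here $\mathcal R$ and all its scaled derivatives are bounded by $C_{\eps,n}A^{-1/3}$. This proves property~\eqref{eNon1}.

If $v^n\to v$ in $\Kc$, then the corresponding maps $U$ converge uniformly on $Q$, and so do the maps $Z$ on their disc, by \eqref{fBi}. Hence the maps $Z^*$ converge with all their derivatives, which proves property~\eqref{eNon4}.

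\Step4 The corrector. By \eqref{fBi}, the function $c=(b/\overline b)\circ U$ is defined on $\{|P|\le2d_2\}$. It has modulus $1$ and is H\"older continuous with exponent $1/3$ and constant $C_\eps$. Thus $c^*=\psi_\mu\star c$ satisfies, near $\Sigma$,
\begin{equation}\label{fc}
|c^*|\le1,\qquad|c^*-c|\le C_\eps A^{-\frac16},\qquad|D^nc^*|\le C_{\eps,n}A^{\frac n2-\frac16}\quad(n\ge1).
\end{equation}
We set $\widetilde w_j=(2i\lambda_{j+1}^2)^{-1}c^*\overline p$. Since $(i\partial_s+\Delta_y)\overline p=\overline{(i\partial_s+\Delta_y)p}+2i\overline p_s$, it follows from \eqref{fp} and \eqref{fc} that
\begin{equation}\label{fCor}
(i\partial_t+\Delta)\widetilde w_j=\frac1{2iA}(i\partial_s+\Delta_y)(c^*\overline p)=c^*\overline f+\Oc(A^{-\frac16}).
\end{equation}
Together with \eqref{ff}, \eqref{fc} and Lemma~\ref{eApp}~\eqref{eApp1}, this gives the estimate of $\partial_t^m\widetilde F_j$. Next, $|\partial_t^m\widetilde w_j|\le C_{\eps,m}\lambda_{j+1}^{2m-2}$, and $r\le1/\lambda_j$ on the support. Hence, by \eqref{fLam},
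\[
h^{-\sigma}r^\nu|\delta_h^k\widetilde w_j|\le C_\eps\lambda_{j+1}^{2\sigma-2}\lambda_j^{-\nu}=C_\eps A^{-1}.
\]
The two other terms of $\|\widetilde w_j\|_X$ are at most $C_\eps\lambda_{j+1}^{-2}\le C_\eps A^{-1}$. This proves property~\eqref{eNon2}.

\Step5 Proof of \eqref{eNon3}. Let $y_0\le y\le y_1$, $P=(s,y^2)$ and $z=u(t,r)/A$.

If $P\notin Q$, then $\widetilde F_j=0$. Moreover, $|z|\le1-2d_1+2\eps^{2/5}<1-d_1$ by \eqref{fOut} and \eqref{fEb}, so that $g_j(u)=0$.

If $P\in Q$, then $z=U(P)$. When $|z-1|>d_1$, we have $|P|>d_2$ by \eqref{fBi}, and again $g_j(u)=\widetilde F_j=0$. When $|z-1|\le d_1$, we have $Z(z)=P$ and $F_j(t,r)=f(P)$. By \eqref{fZ} and \eqref{ff}, $|f(Z^*(z))-f(P)|\le C_\eps A^{-1/3}$. If $f(P)\ne0$, then $|(b^*/\overline{b^*})(z)-c^*(P)|\le C_\eps A^{-1/6}$ by \eqref{fb} and \eqref{fc}. The conclusion follows by comparing \eqref{fgj} with \eqref{fCor}.
\end{proof}

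\section{The error estimate}\label{sErr}

Given $v\in\Kc$ and $u=w+v$, we set
\[
G=\sum_{j\ge0}G_j,\qquad g=\frac{\partial G}{\partial\overline z},\qquad\widetilde F=\sum_{j\ge0}\widetilde F_j,\qquad H=g(u)-\widetilde F.
\]
The supports of the $G_j$ are disjoint and go to infinity. Thus $G$ is smooth, is bounded with all its derivatives, and vanishes on $\{|z|\le A_0/2\}$. Moreover, $|D^ng|\le C$ for $n\le k$. The $\widetilde w_j$ also have disjoint supports, so that $|H|\le C$.

Since $|u|\le Cr^{-a}$, the functions $g(u)$, $F$ and $\widetilde F$ vanish for $r\ge R:=C/\lambda_0$. They also vanish for $t\le-1$, since there $|u|=|w_0|<A_0/2$. The following estimate is the key point of the construction.

\begin{prop}\label{eErr}
For all $v\in\Kc$, we have $[H]\le C\eps^{\frac65}+o(1)$.
\end{prop}

\begin{proof}
Fix $h>0$, $t\in\R$ and $0<r\le R$, and set $\xi=hr^{-a-2}$. We claim that
\begin{equation}\label{fClaim}
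|\delta_h^kH(t,r)|\le C\min\{1,(\beta\xi)^k\}+C\min\{\kappa,\xi^k\}+C_\eps r^{\frac a2}\xi^\sigma,
\end{equation}
where $\kappa=C_\eps A_0^{-1/6}$. Since $|H|\le C$, we may suppose $\xi\le1/\beta$.

Let $t_l=t+lh$ for $0\le l\le k$. We apply Lemma~\ref{eComp} with $\phi(s)=r^au(r^2s,r)$, $B=r^{-a}$, $\eta=h/r^2$ and $K=1/\beta$. This is possible because $\|u\|_X\le C$ and $\eta=\xi r^a=o(1)$. We obtain, for each $l$,
\begin{equation}\label{fgu}
|\delta_h^k[g(u)](t,r)|\le C\bigl(\xi\,r^{a+2}|u_t(t_l,r)|\bigr)^k+C_\eps r^{\frac a2}\xi^\sigma.
\end{equation}
Next, by Proposition~\ref{eNon}~\eqref{eNon2} and \eqref{fLam},
\[
|\delta_h^k\widetilde F_i|\le C(h\lambda_{i+1}^2)^k=C\bigl(\xi(\lambda_ir)^{a+2}\bigr)^k,
\]
and $\widetilde F_i(\cdot,r)=0$ if $\lambda_ir\ge1$. Let $F^\flat$ be the sum of the $\widetilde F_i(\cdot,r)$ over the indices $i$ such that $\lambda_ir<y_0$. Then
\begin{equation}\label{fFl}
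|\delta_h^k\widetilde F|\le C\xi^k,\qquad|\delta_h^kF^\flat|\le C(\beta\xi)^k.
\end{equation}
Since $r^{a+2}|u_t|\le C$ by Lemma~\ref{eX}, estimates \eqref{fgu} and \eqref{fFl} show that $|\delta_h^kH|\le C\xi^k+C_\eps r^{a/2}\xi^\sigma$. To prove \eqref{fClaim}, it therefore suffices to show that
\begin{equation}\label{fClaim2}
|\delta_h^kH(t,r)|\le C(\beta\xi)^k+C\kappa+C_\eps r^{\frac a2}\xi^\sigma.
\end{equation}

Suppose first that $\lambda_jr\notin[y_0,y_1]$ for all $j$. Then $\widetilde F(\cdot,r)=F^\flat$. Moreover, $r^{a+2}|u_t|\le C\beta$ by Lemma~\ref{eApp}~\eqref{eApp2} and Lemma~\ref{eX}. Hence \eqref{fClaim2} follows from \eqref{fgu} and \eqref{fFl}.

Otherwise there is exactly one $j$ such that $y:=\lambda_jr\in[y_0,y_1]$, and $\widetilde F(\cdot,r)=F^\flat+\widetilde F_j(\cdot,r)$. We set $s_l=\lambda_j^2t_l$ and distinguish two cases.

\smallskip
\emph{Case 1: $|W(s_l,y)|\le4\eps y^{-a}$ for some $l$.} By \eqref{fGauss}, \eqref{fE} and \eqref{fEb},
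\[
r^{a+2}|u_t(t_l,r)|=y^{a+2}|W_s+\partial_sE_j|(s_l,y)\le C\beta.
\]
Since $4\eps y^{-a}<1/2$, we have $(s_l,y^2)\notin Q$ by \eqref{fQ}. Furthermore, $|s_{l'}-s_l|\le k\xi y^{a+2}/A_j=o(1)$ for all $0\le l'\le k$. Thus none of the points $(t_{l'},r)$ belongs to $\Sigma_j$, and $\delta_h^k\widetilde F_j(t,r)=0$. Again \eqref{fClaim2} follows from \eqref{fgu} and \eqref{fFl}.

\smallskip
\emph{Case 2: $|W(s_l,y)|>4\eps y^{-a}$ for all $l$.} By \eqref{fE} and \eqref{fEb},
\[
2\eps y_1^{-a}A_j\le|u(t_l,r)|\le2A_j.
\]
As $A_i/A_{i+1}=o(1)$, these values lie outside the support of $g_i$ for every $i\ne j$. Hence $H=g_j(u)-\widetilde F_j-F^\flat$ at all the points $(t_l,r)$. Estimate \eqref{fClaim2} follows from Proposition~\ref{eNon}~\eqref{eNon3} and \eqref{fFl}.

\smallskip
This proves \eqref{fClaim}, whose right-hand side is independent of $t$. By \eqref{fExp}, $h^{-\sigma}r^{\nu+1}dr=\xi^{-\sigma}dr/r$. Since $0<\sigma<k$, we conclude that
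\begin{align*}
[H]&\le C\int_0^\infty\bigl(\min\{1,(\beta\xi)^k\}+\min\{\kappa,\xi^k\}\bigr)\frac{d\xi}{\xi^{\sigma+1}}+C_\eps\int_0^Rr^{\frac a2-1}dr\\
&\le C\beta^\sigma+C\kappa^{1-\frac\sigma k}+C_\eps R^{\frac a2}.
\end{align*}
The last two terms are $o(1)$, and $\beta^\sigma\le\beta^2=\eps^{6/5}$.
\end{proof}

\section{Proof of Theorems~\ref{eMain} and~\ref{eGrow}}\label{sProof}

\begin{proof}[Proof of Theorem~$\ref{eGrow}$]
Property~\eqref{eGrow1} follows from Proposition~\ref{eReg} and \eqref{fAlt}. In the situation of \eqref{eGrow2}, the mass $\|u\|_{L^2}^2$ and the energy $\int\bigl(|\nabla u|^2+\int_0^{|u|^2}f\bigr)$ are conserved. They bound $u$ in $H^1$. This is immediate if $f$ is bounded below, and follows from $|f(|z|^2)|\le C(1+|z|)^\alpha$ and the Gagliardo--Nirenberg inequality if $\alpha<4/N$. In both cases $2^*>N\alpha/2$, and we apply \eqref{eGrow1} with $p=2^*$.
\end{proof}

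\begin{proof}[Proof of Theorem~$\ref{eMain}$]
Suppose first that $N\le13$. Since $Dg$ is bounded, the $L^2$ norms of $u$ and $u_t$ grow at most exponentially. If $N\ge4$, we apply Theorem~\ref{eGrow}~\eqref{eGrow1} with $\alpha=0$ and $p=2$. If $N\le3$, the equation bounds $u$ in $H^2\hookrightarrow L^\infty$ on bounded time intervals, and we apply \eqref{fAlt}. This proves \eqref{eMain1}.

Suppose now $N\ge14$. Given $v\in\Kc$, let $u$, $g$ and $H$ be as in Section~\ref{sErr}, and set
\[
\Phi(v)=\Dc\bigl(g(u)-F\bigr)=\Dc H+\sum_{j\ge0}\widetilde w_j.
\]
The second equality holds because $\Dc(i\partial_t+\Delta)\widetilde w_j=\widetilde w_j$ and $\sum(i\partial_t+\Delta)\widetilde w_j$ converges in $L^1(\R,L^2)$. The function $\Phi(v)$ vanishes for $t\le-1$. By Lemma~\ref{eDuh}, Proposition~\ref{eErr} and Proposition~\ref{eNon}~\eqref{eNon2},
\[
\|\Phi(v)\|_X\le C\eps^{\frac65}+o(1).
\]
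We fix $\eps$ so small that $C\eps^{6/5}\le\eps/2$, and then $\lambda_0$ so large that the term $o(1)$ is at most $\eps/2$. Thus $\Phi$ maps $\Kc$ into itself.

Let $v^n\to v$ in $\Kc$. By Proposition~\ref{eNon}~\eqref{eNon4}, the corresponding nonlinearities $g^n$ converge to $g$ locally uniformly. Hence $g^n(w+v^n)\to g(u)$ pointwise. These functions are uniformly bounded and supported in $\{t\ge-1,\ r\le R\}$, so that $\Phi(v^n)(t)\to\Phi(v)(t)$ in $L^2$ for every $t$. Since $\Kc$ is compact, $\Phi(v^n)\to\Phi(v)$ in $\Kc$. Therefore $\Phi$ is continuous, and by the Schauder--Tychonoff theorem it has a fixed point $v$.

Let $u$, $G$ and $g$ be associated with this fixed point. By Lemma~\ref{eApp}~\eqref{eApp1},
\[
u=w_0+\Dc F+\Dc\bigl(g(u)-F\bigr)=w_0+\Dc g(u).
\]
Consequently $u(\cdot-1)\in C([0,\infty),L^2(\R^N))$ solves \eqref{NLSI} with the Gaussian initial value $\varphi=w_0(-1)$. As $g$ is globally Lipschitz, Gronwall's lemma shows that it coincides on $[0,\Tma)$ with the smooth solution of \eqref{NLS}. On the other hand, by \eqref{fE} and \eqref{fEb},
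\[
|u(0,\lambda_j^{-1})|\ge(e^{-1}-2\eps)A_j\longrightarrow\infty\qquad\text{as }j\to\infty.
\]
Since $u(0,\cdot)$ is continuous for $r>0$, it does not belong to $L^\infty(\R^N)$. We conclude that $\Tma\le1$, which proves \eqref{eMain2}.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{eComp}}

Let $\widetilde\phi=\sum_{2^n\eta\le1}\phi_n$. Since $k-1\le\sigma<k$, Lemma~\ref{eZyg} and Bernstein's inequality give
\begin{gather*}
|\phi-\widetilde\phi|\le C\eta^\sigma,\qquad|\phi'-\widetilde\phi'|\le C\eta^{\sigma-1},\qquad|\widetilde\phi^{(k)}|\le C\eta^{\sigma-k},\\
|\widetilde\phi^{(m)}|\le C\log(2/\eta)\qquad\text{for }1\le m\le k-1.
\end{gather*}
Moreover, $\phi'$ is H\"older continuous of exponent $1/2$, because $\sigma\ge2$. Hence $|\widetilde\phi'|\le|\phi'(s')|+C\eta^{1/2}$ on $I=[s,s+k\eta]$. As $g$ is Lipschitz,
\[
|\delta_\eta^k[g(B\phi)](s)|\le CB\eta^\sigma+\eta^k\sup_I\bigl|[g(B\widetilde\phi)]^{(k)}\bigr|.
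\]
By the chain rule, the last term is bounded by a finite sum of terms
\[
C\eta^kB^n\prod_{i=1}^n\sup_I|\widetilde\phi^{(m_i)}|,\qquad m_i\ge1,\quad m_1+\dots+m_n=k.
\]
If $n=1$, such a term is at most $CB\eta^\sigma=CB^{1-\sigma}\xi^\sigma\le CB^{-1}\xi^\sigma$. If $n=k$, it is at most
\[
C(\xi|\phi'(s')|)^k+C\xi^k\eta\le C(\xi|\phi'(s')|)^k+C_KB^{-1}\xi^\sigma.
\]
If $1<n<k$, then all the $m_i$ are at most $k-1$, and the term is bounded by
\[
CB^{k-1}\eta^k\log^k(2/\eta)=CB^{-1}\xi^k\log^k(2B/\xi)\le C_KB^{-\frac12}\xi^\sigma,
\]
since $k>\sigma$ and $\xi\le K$. Adding these estimates proves the lemma.\qed

\begin{thebibliography}{99}

\bibitem{BvW} P. Brenner and W. von Wahl, Global classical solutions of nonlinear wave equations, Math. Z. {\bf 176} (1981), 87--121.

\bibitem{Caz} T. Cazenave, \emph{Semilinear Schr\"odinger equations}, Courant Lecture Notes in Mathematics {\bf 10}, Amer. Math. Soc., 2003.

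\bibitem{CFH} T. Cazenave, D. Fang and Z. Han, Local well-posedness for the $H^2$-critical nonlinear Schr\"odinger equation, Trans. Amer. Math. Soc. {\bf 368} (2016), 7911--7934.

\bibitem{DL} R. A. DeVore and G. G. Lorentz, \emph{Constructive approximation}, Springer, 1993.

\bibitem{GV} J. Ginibre and G. Velo, On the global Cauchy problem for some non linear Schr\"odinger equations, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 1} (1984), 309--323.

\bibitem{Hay} N. Hayashi, Classical solutions of nonlinear Schr\"odinger equations, Manuscripta Math. {\bf 55} (1986), 171--190.

\bibitem{Hen} D. Henry, \emph{Geometric theory of semilinear parabolic equations}, Lecture Notes in Mathematics {\bf 840}, Springer, 1981.

\bibitem{Kato} T. Kato, On nonlinear Schr\"odinger equations, Ann. Inst. H. Poincar\'e Phys. Th\'eor. {\bf 46} (1987), 113--129.

\bibitem{Pec} H. Pecher, Solutions of semilinear Schr\"odinger equations in $H^s$, Ann. Inst. H. Poincar\'e Phys. Th\'eor. {\bf 67} (1997), 259--296.

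\bibitem{PvW} H. Pecher and W. von Wahl, Time dependent nonlinear Schr\"odinger equations, Manuscripta Math. {\bf 27} (1979), 125--157.

\bibitem{Tao} T. Tao, Finite time blowup for high dimensional nonlinear wave systems with bounded smooth nonlinearity, arXiv:1603.01908 (2016).

\bibitem{TH} M. Tsutsumi and N. Hayashi, Classical solutions of nonlinear Schr\"odinger equations in higher dimensions, Math. Z. {\bf 177} (1981), 217--234.

\end{thebibliography}

\end{document}
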